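\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\numberwithin{equation}{section}

\def\PP{\mathbf P}
\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\ra{\rightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}

\title{Secant defects of dual defective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth nonlinear complex projective variety whose dual variety is not a hypersurface. We prove that the secant defect of $X$ is at most six, so that $\dim X\le \codim X+5$. Both bounds are attained by the spinor tenfold. They follow from an obstruction which involves only the cohomology of $X$ in degrees at most six.
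\end{abstract}

\noindent{\bf Keywords.} Dual variety, dual defect, secant defect, small codimension, Fano manifold

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Smooth projective varieties whose dual is not a hypersurface have been studied since the work of Landman and Ein, and they appear to be very rare. Let $X\subset\PP^N$ be a smooth connected nonlinear complex variety, of dimension $n$ and codimension $c$. Its dual defect and its secant defect are
$$k=N-1-\dim X^\vee \qquad\mathrm{and}\qquad \delta=2n+1-\dim\Sec(X),$$
where $X^\vee$ is the dual variety and $\Sec(X)$ the secant variety. Note that $\delta\ge n-c+1$. One calls $X$ \emph{dual defective} when $k>0$. Up to isomorphic projection, the known examples of Picard number one are the Grassmannians $G(2,2r+1)$ with $r\ge 2$ and their hyperplane sections, and the spinor tenfold in $\PP^{15}$ and its linear sections of codimension at most three.

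How small can the codimension of a dual defective variety be? Landman's duality defect conjecture, which would follow from Hartshorne's conjecture on complete intersections, predicts that $n\le 2c$. It was proved for $c=2$ in \cite{ein} and \cite{hs}, and in several other cases with $c\le 5$ in \cite{jor}. Much more is expected. A conjecture of Ionescu and Russo \cite[Conjecture 4.6]{ir} implies that $\delta=k+2$ when the Picard group is cyclic, and $k\le 4$ in all the examples above. So $\delta$, and with it $n-c$, should be bounded independently of the dimension, by the values they take on the spinor tenfold. We prove this unconditionally (Theorem \ref{main}).

\begin{maintheorem}
A smooth nonlinear dual defective variety has secant defect at most six. In particular, the dual of a smooth nonlinear variety with $\dim X\ge\codim X+6$ is a hypersurface.
\end{maintheorem}

In terms of the ambient space, the range $n>\frac23N$ of Landman's conjecture is replaced by $n\ge \frac12N+3$, and the spinor tenfold shows that this cannot be weakened to $n\ge\frac12N+\frac52$. We do not prove the equality $\delta=k+2$.

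The codimension is used only through the Barth--Larsen theorem. What we actually show (Theorem \ref{chern}) is that $X$ is never dual defective under the following condition:
\begin{equation}\label{H}\tag{H}
b_2(X)=b_4(X)=1,\qquad c_2(X)\in\ZZ h^2,\qquad c_3(X)\in\ZZ h^3.
\end{equation}
Here $h$ is the hyperplane class, and Chern classes are taken in rational cohomology. After a reduction to $k=1$, the proof has three steps.
\begin{enumerate}
\item The conormal variety is a projective bundle over $X$. Away from a subset of codimension four in the normalization of $X^\vee$, it is also the projectivization of a sheaf of rank two. Comparing the two resulting expressions for its third Chern character gives a cubic relation, whose leading coefficient $\nu$ is an integer (Proposition \ref{cubic}).
\item The geometry of the lines on $X$ shows that $\nu>-1$, and the log-concavity of the polar degrees shows that $\nu<1$ (Proposition \ref{nuzero}).
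\item When $\nu=0$, a general threefold section of $X^\vee$ is smooth, and it is the zero locus of a section of a rank two bundle on $\PP^5$. This bundle must split, which its Chern classes forbid.
\end{enumerate}

The cubic relation can be seen as a global form of Ein's self-duality for the normal bundle of a contact locus \cite{ein}. The idea of using the Barth--Larsen theorem to turn the problem into one about integers goes back to Holme, see \cite{jor}. Our local study of the conormal variety follows the slicing method of Andreatta and Wi\'sniewski \cite{aw}. Landman's conjecture and the relation between the two defects are also the subject of a recent preprint of Fedorov \cite{fed}. We do not use that work and have not made a detailed comparison with its statements; we claim no priority for Landman's conjecture itself.

\section{Dual defective varieties}

\subsection{Contact loci}

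We work over the complex numbers, and cohomology has rational coefficients unless otherwise specified. Throughout, $X\subset\PP^N=\PP(V)$ is smooth, connected and nonlinear. We will use two standard facts, see \cite[Theorems 2.3 and 2.4]{ein} and \cite{tev}. Suppose that $k>0$.
\begin{enumerate}
\item A general tangent hyperplane $H$ is tangent to $X$ along a linear space of dimension $k$, its contact locus. The affine tangent space to $X^\vee$ at $H$ consists of the linear forms that vanish on this locus. Moreover $n-k=2a$ for some integer $a\ge 1$, and $-K_X$ has degree $a+k+1$ on the lines of the contact locus.
\item A general hyperplane section of $X$ has dual defect $k-1$.
\end{enumerate}

\begin{lemma}\label{reduction}
If some dual defective variety satisfies \eqref{H}, then there is one with $k=1$ and $n=2a+1\ge 7$.
\end{lemma}

\begin{proof}
Since $b_2(X)=1$, the variety $X$ is Fano, with $\Pic(X)=\ZZ h$ and $-K_X=(n+1-a)h$. If $a=1$, then $X$ is a quadric by the Kobayashi--Ochiai theorem \cite{ko}, so $k=0$.

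If $a=2$, then $X$ is a del Pezzo manifold of dimension at least five, with $h$ very ample. By Fujita's classification \cite{fuj}, it is a cubic, an intersection of two quadrics, the Grassmannian $G(2,5)$ or a hyperplane section of the latter. The first two are not dual defective, and the last two have $b_4=2$.

Hence $a\ge 3$. Cut $X$ by $k-1$ general hyperplanes. The result has dimension $2a+1$ and dual defect one, and it satisfies \eqref{H} by adjunction and the Lefschetz hyperplane theorem.
\end{proof}

\emph{From now until the end of the proof of Theorem \ref{chern}, we assume that $X$ satisfies \eqref{H}, that $k=1$, and that $n=2a+1$ with $a\ge 3$.} Thus $-K_X=(a+2)h$ and $N=2a+1+c$. Smooth nonlinear hypersurfaces are not dual defective, so $c\ge 2$ and $N\ge 9$.

\subsection{Two integers}

For a class $F$ in the Grothendieck group of vector bundles, we write $P_j(F)=j!\ch_j(F)$ for the $j$-th power sum of its Chern roots. Let $Q=\cN_{X/\PP^N}(-h)$ be the twisted normal bundle, so that
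\begin{equation}\label{TX}
T_X=V\otimes\cO(h)-Q(h)-1.
\end{equation}
By \eqref{H} we have $c_1(Q)=ah$, $c_2(Q)=q_2h^2$ and $c_3(Q)=q_3h^3$ for some integers $q_2,q_3$. Therefore $P_j(Q)=p_jh^j$ for $j\le 3$, where
$$p_1=a,\qquad p_2=a^2-2q_2,\qquad p_3=a^3-3aq_2+3q_3.$$
The following two combinations will control everything:
\begin{align*}
\mu&=\frac{a+p_2}{2}=\binom{a+1}{2}-q_2,\\
\nu&=\frac{a+3p_2+2p_3}{6}=\frac{a(a+1)(2a+1)}{6}-(a+1)q_2+q_3.
\end{align*}
Both of them are integers.

\begin{lemma}\label{lines}
We have $\mu>0$.
\end{lemma}

\begin{proof}
The contact lines cover $X$. The lines of $X$ through a general point $x$ form a smooth variety $L\subset\PP(T_xX)=\PP^{2a}$ of dimension $a$. Since $\Pic(X)$ is cyclic and $a\ge (n-1)/2$, a theorem of Hwang asserts that $L$ is irreducible and spans $\PP^{2a}$; see \cite{hwang} and \cite[Theorem 2.1]{ir}.

Let $\xi$ be the hyperplane class of $L$. Let $\pi$ and $ev$ be the maps from the universal line to $L$ and to $X$. By \cite[Proposition 4.2]{druel}, in the form given in \cite[Sections 1 and 2]{ac},
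$$c_1(L)=\pi_*ev^*\ch_2(T_X)+\frac a2\,\xi,\qquad\mathrm{and}\qquad \pi_*ev^*h^2=\xi.$$
From \eqref{TX} we get $P_2(T_X)=(2-p_2)h^2$, hence $c_1(L)=(a+1-\mu)\xi$. By the Kobayashi--Ochiai theorem $\mu\ge 0$, with equality only if $L$ is a linear space. This is excluded because $L$ spans $\PP^{2a}$.
\end{proof}

\section{The conormal scroll}

The conormal variety $I\subset X\times\PP(V^\vee)$ is the bundle of lines in $Q^\vee$. It is smooth of dimension $N-1$. Let
$$I\stackrel{\phi}{\longrightarrow}B\stackrel{g}{\longrightarrow}\PP(V^\vee)$$
be the Stein factorization of its second projection. Then $B$ is the normalization of $X^\vee$, of dimension $N-2$, and the general fiber of $\phi$ is a contact line. We denote by $t$ the hyperplane class of $\PP(V^\vee)$, and we omit pull-backs from the notation.

We have $\Pic(I)=\ZZ h\oplus\ZZ t$, and by \eqref{H} the space $H^4(I)$ is spanned by $h^2$, $ht$ and $t^2$. The relative Euler sequence and \eqref{TX} give
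\begin{equation}\label{TI}
T_I=V\otimes\cO(h)-Q(h)+Q^\vee(t)-2,\qquad\qquad -K_I=2h+ct.
\end{equation}

\subsection{Large fibers}

For $m\ge 2$, let $J_m\subset I$ be the union of the irreducible components of dimension at least $m$ of the fibers of $\phi$. This is a proper closed subset of $I$.

\begin{lemma}\label{divisors}
Every prime divisor of $B$ is Cartier, and linearly equivalent to a positive multiple of $t$. Every irreducible component $W$ of $J_m$ has codimension at least two in $I$, and $\dim\phi(W)\le\dim W-m$.
\end{lemma}

\begin{proof}
A prime divisor $D\subset I$ which does not dominate $B$ has degree zero on the general fiber. Its class is therefore a multiple of $t$. Since $\phi_*\cO_I=\cO_B$, it is the pull-back of an effective Cartier divisor of $B$ in the corresponding linear system.

Given a prime divisor of $B$, choose such a $D$ dominating it. The Cartier divisor we obtain is supported on the given one, and has multiplicity one because $D$ is reduced. This proves the first assertion.

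A general point of $W$ lies on a fiber component of dimension at least $m$, which is necessarily contained in $W$. This gives the inequality. Finally $W$ is not a divisor, since we have just seen that its image would then have dimension at least $N-3$.
\end{proof}

Let $B^\circ=B\setminus\phi(J_3)$ and $I^\circ=\phi^{-1}(B^\circ)$. By the Lemma, the complement of $B^\circ$ has codimension at least four. So general linear sections of $B$ of dimension at most three are contained in $B^\circ$.

\subsection{Local structure}

Let $\cE$ be the restriction of $\phi_*\cO_I(h)$ to $B^\circ$, a torsion free sheaf of rank two. The next statement belongs to the theory of adjunction theoretic scrolls \cite{aw,bw}. We include a proof in the form that we need.

\begin{proposition}\label{local}
The variety $B^\circ$ is smooth. There is an exact sequence
$$0\ra\cK\ra V^\vee\otimes\cO_{B^\circ}\ra\cE\ra 0$$
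with $\cK$ locally free of rank $N-1$, and $I^\circ\subset B^\circ\times\PP(V)$ is the zero scheme of the induced section of $\cK^\vee(h)$.
\end{proposition}

\begin{proof}
Fix $z\in B^\circ$. Two general linear forms $\ell_1,\ell_2\in V^\vee$ cut out a smooth subvariety $S\subset I$ of codimension two, which meets $\phi^{-1}(z)$ in a finite, possibly empty, set.

By \eqref{TI} and relative Kodaira vanishing, $R\phi_*\cO_I=\cO_B$ and $R\phi_*\cO_I(-h)=0$. Moreover $R^2\phi_*\omega_I$ is torsion free \cite[Theorem 2.1]{kol} and generically zero, so that $R^2\phi_*\cO_I(-2h)=0$. Pushing forward the Koszul complex of $S$, and its twist by $\cO(h)$, we find that $\cO_B\ra\phi_*\cO_S$ is surjective and that the sequence
$$0\ra\cO_{B}^{\oplus 2}\xrightarrow{(\ell_1,\ell_2)}\phi_*\cO_I(h)\ra\phi_*\cO_S(h)\ra 0$$
is exact. We now work in a neighborhood of $z$. There $S\ra B$ is finite, hence a closed embedding.

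If $S$ misses $\phi^{-1}(z)$, then $\cE$ is free with basis $\ell_1,\ell_2$. Otherwise $S$ is identified with a smooth divisor through $z$. This divisor is Cartier by Lemma \ref{divisors}, so $B$ is smooth at $z$. In this case $\cE$ is generated by $\ell_1,\ell_2$ and a third linear form $\ell_0$, subject to a single relation $u_0\ell_0+u_1\ell_1+u_2\ell_2=0$, where $u_0$ is an equation of the divisor. The $u_i$ have no common factor since $\cE$ is torsion free.

In both cases $V^\vee$ generates $\cE$, and the kernel $\cK$ is locally free. The zero scheme in the statement is $\operatorname{Proj}\operatorname{Sym}\cE$, and it contains $I^\circ$. Locally it is either $B\times\PP^1$, or the hypersurface $\sum u_iy_i=0$ in $B\times\PP^2$. So it is integral of dimension $N-1$, and it coincides with $I^\circ$. This also shows that $B$ is smooth at $z$ in the first case.
\end{proof}

Note that the first case occurs whenever $z\notin\phi(J_2)$, so $\cE$ is locally free outside $\phi(J_2)$. Let $E=N+1-\cK$ be the class of $\cE$ in the Grothendieck group of $B^\circ$, and let $E^\vee=N+1-\cK^\vee$. Since $I^\circ$ has the expected codimension in $B^\circ\times\PP(V)$, we get a second expression for its tangent bundle:
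\begin{equation}\label{TI2}
T_{I^\circ}=T_{B^\circ}+E^\vee(h)-1.
\end{equation}
For the same reason the classes
$$s_j=\phi_*(h^{j+1})\in H^{2j}(B^\circ)$$
are the Chern classes of $\cK^\vee$. In particular $\phi_*h=1$, while $\phi_*1=0$. Newton's formulas express the power sums $r_j=P_j(E)$ as
\begin{equation}\label{newton}
r_1=s_1,\qquad r_2=2s_2-s_1^2,\qquad r_3=3s_3-3s_1s_2+s_1^3.
\end{equation}

Let $\widehat T$ be the dual of the bundle of first jets of $\cO_{B^\circ}(t)$. It is an extension of $T_{B^\circ}(-t)$ by $\cO(-t)$. The differential of $g$ defines a morphism $\widehat T\ra V^\vee\otimes\cO_{B^\circ}$.

\begin{lemma}\label{tangent}
We have $s_1=at$, and this morphism maps $\widehat T$ isomorphically onto $\cK$.
\end{lemma}

\begin{proof}
Apply $P_2$ to \eqref{TI} and \eqref{TI2}. Modulo classes pulled back from $B^\circ$, we get $2h^2-2aht$ and $2h^2-2r_1h$. Pushing forward yields $r_1=at$. Comparing first Chern classes then gives $c_1(T_{B^\circ})=(c+a)t$, and therefore
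$$c_1(\widehat T)=(c+a-N+1)t=-at=c_1(\cK).$$

At a general point, the image of $\widehat T$ is the affine tangent space to $X^\vee$. This is the space of linear forms vanishing on the contact line, that is, the fiber of $\cK$. Since $\cE$ is torsion free, our morphism factors through a map $\widehat T\ra\cK$, which is generically an isomorphism. Its degeneracy divisor has class zero in $H^2(B^\circ)$. But $t\ne 0$ in this group, as $B^\circ$ contains complete curves. So by Lemma \ref{divisors} the divisor is empty.
\end{proof}

\subsection{A cubic relation}

\begin{proposition}\label{cubic}
The following relation holds in $H^6(I^\circ)$:
\begin{equation}\label{rel}
\nu h^3-\mu h^2t+\Big(s_2-\binom a2t^2\Big)h=s_3-(a-1)s_2t+\frac{a(a-1)(2a-1)}{6}\,t^3.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{tangent}, $T_{B^\circ}=\cK(t)-1$. Combining this with \eqref{TI} and \eqref{TI2}, we obtain on $I^\circ$ the symmetric identity
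$$(N+1)\cO(h)-Q(h)+Q^\vee(t)=(N+1)\cO(t)-E(t)+E^\vee(h).$$
Apply $P_3$, remembering that $N+1=2a+2+c$, that $Q$ has rank $c$ and that $E$ has rank two. The left hand side gives
$$(2-a-3p_2-2p_3)h^3+3p_2h^2t-3aht^2+ct^3,$$
and the right hand side gives
$$2h^3-3ah^2t+3r_2h+(c-a)t^3-3r_2t-2r_3.$$
By the definition of $\mu$ and $\nu$, their equality reads
$$6\nu h^3-6\mu h^2t+3(at^2+r_2)h=at^3+3r_2t+2r_3.$$
Now substitute \eqref{newton}, with $s_1=at$, and divide by six.
\end{proof}

\section{Bounding the secant defect}

Consider the polar degrees $d_j=h^{j+1}t^{N-2-j}$, computed on $I$. They are nonnegative, and $d_0=\deg X^\vee>0$. For $j\le 3$, $d_j$ is the integral of $s_j$ over a general $j$-dimensional linear section of $B$. In particular $d_1=ad_0$. We let
$$\sigma=d_2/d_0,\qquad \tau=d_3/d_0.$$

\subsection{Log-concavity}

\begin{proposition}\label{nuzero}
We have $\nu=0$. Moreover $s_2=\sigma t^2$ and $s_3=\tau t^3$, with
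\begin{equation}\label{values}
\sigma=a\mu+\binom a2,\qquad \tau=(2a-1-\mu)\sigma-\frac{a(a-1)(5a-1)}{6}.
\end{equation}
\end{proposition}

\begin{proof}
Pushing \eqref{rel} forward to $B^\circ$, we get
\begin{equation}\label{first}
(\nu+1)s_2=\Big(a\mu+\binom a2\Big)t^2.
\end{equation}
Integrate over a general surface section. The right hand side is positive by Lemma \ref{lines}, and $d_2\ge 0$. Hence $\nu>-1$, and $s_2=\sigma t^2$.

Next we multiply \eqref{rel} by $h$ before pushing it forward. This gives
\begin{equation}\label{second}
(\nu-1)s_3=\Big((\mu-2a+1)\sigma+\frac{a(a-1)(5a-1)}{6}\Big)t^3.
\end{equation}
Integrate over a general threefold section, multiply by $a$, and eliminate $a\mu$ by means of \eqref{first}:
$$(\nu-1)a\tau=(\nu+1)\sigma^2-\frac{a(5a-3)}{2}\,\sigma+\frac{a^2(a-1)(5a-1)}{6}.$$
Since $h$ and $t$ are nef, the Khovanskii--Teissier inequality \cite[Section 1.6]{laz} gives $d_1d_3\le d_2^2$, that is, $a\tau\le\sigma^2$. If $\nu\ge 1$, we deduce that
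$$2\sigma^2-\frac{a(5a-3)}{2}\,\sigma+\frac{a^2(a-1)(5a-1)}{6}\le 0.$$
But the discriminant of this quadratic polynomial in $\sigma$ is $-a^2(a+1)(5a-11)/12$, which is negative because $a\ge 3$.

So $-1<\nu<1$, and being an integer, $\nu$ is zero. The other assertions now follow from \eqref{first} and \eqref{second}.
\end{proof}

\subsection{Jumping fibers}

We introduce the numbers
$$e=a^2-\sigma,\qquad \varepsilon=\tau-a\sigma+ae.$$
They are such that $c_2(E)=et^2$ and $c_3(E)=\varepsilon t^3$. The second one detects the fibers of dimension two.

\begin{lemma}\label{hankel}
Let $W\subset I$ be an irreducible subvariety of codimension two, such that $\dim\phi(W)\le N-5$. Then $\dim\phi(W)=N-5$ if and only if $\varepsilon\ne 0$.
\end{lemma}

\begin{proof}
Write $[W]=\alpha h^2+\beta ht+\gamma t^2$. By assumption $[W]t^{N-4}=0$. Multiplying by $t$ and by $h$, and using $t^{N-1}=0$, we get
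$$\alpha a+\beta=0,\qquad \alpha\sigma+\beta a+\gamma=0.$$
Hence $[W]=\alpha(h^2-aht+et^2)$, and $\alpha\ne 0$ since $[W]\ne 0$. It follows that $[W]h^2t^{N-5}=\alpha\varepsilon d_0$. As $h$ is ample on the fibers of $\phi$, this number is nonzero exactly when $\dim\phi(W)=N-5$.
\end{proof}

\begin{proposition}\label{nojump}
We have $\varepsilon=0$. Consequently $\phi(J_2)$ has codimension at least four in $B$, and $4e>a^2$.
\end{proposition}

\begin{proof}
By Proposition \ref{nuzero}, the relation \eqref{rel} says that $\mu t(aht-h^2)$ is the pull-back of a class on $B^\circ$. Multiplying by $h$ and pushing forward shows that this class is $\mu et^3$. Since $\mu\ne 0$, we obtain
$$t(h^2-aht+et^2)=0\qquad\mathrm{in}\ H^6(I^\circ).$$
Multiply by $h^2$ and push forward once more: we get $\varepsilon t^4=0$ in $H^8(B^\circ)$.

Suppose that $\varepsilon\ne 0$. By Lemmas \ref{divisors} and \ref{hankel}, no component of $J_3$ has codimension two. Hence $\dim\phi(J_3)\le N-7$. Then $B^\circ$ contains a general four-dimensional linear section of $B$, so $t^4\ne 0$ on $B^\circ$. This contradiction proves that $\varepsilon=0$.

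Now let $W$ be a component of $J_2$. Then $\dim\phi(W)\le N-6$, by Lemma \ref{hankel} if $W$ has codimension two, and by Lemma \ref{divisors} otherwise. This is the second assertion.

Finally, using \eqref{values}, the equation $\varepsilon=0$ becomes
$$6\mu^2+3(a+1)\mu=(a+1)(a+2).$$
For $\mu\ge (a+2)/4$ the left hand side would be at least $(a+2)(9a+12)/8$, which is too large. So $4e-a^2=a(a+2-4\mu)$ is positive.
\end{proof}

\subsection{A threefold in $\PP^5$}

Let $\PP^5\subset\PP(V^\vee)$ be a general linear subspace, and let $M=g^{-1}(\PP^5)$. By Proposition \ref{nojump} and Bertini's theorem, $M$ is a smooth connected threefold which does not meet $\phi(J_2)$.

\begin{proposition}\label{threefold}
The map $M\ra\PP^5$ is a closed embedding, with normal bundle $\cE(t)|_M$. Moreover $H^1(M,\cO_M(j))=H^2(M,\cO_M(j))=0$ for every $j\in\ZZ$.
\end{proposition}

\begin{proof}
Along $M$ the sheaf $\cE$ is locally free, so $\cK$ is a subbundle of $V^\vee\otimes\cO$. By Lemma \ref{tangent}, $g$ is unramified there, with normal bundle $\cE(t)$. The same is then true of $M\ra\PP^5$. By the theorem of Fulton and Hansen \cite[Theorem 3.4.1]{laz}, an unramified morphism from an irreducible projective variety of dimension $m$ to $\PP^r$ is a closed embedding as soon as $2m>r$. This proves the first assertion.

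We claim that $H^i(I,\cO(jt))=0$ for $0<i<N-2$ and all $j$. For $j\ge 0$ this is Kodaira vanishing, since $jt-K_I=2h+(c+j)t$ is ample. For $j<0$ it is the Kawamata--Viehweg vanishing theorem for a nef divisor of numerical dimension $N-2$, see \cite[Section 4.3]{laz}.

Now $\phi^{-1}(M)$ is the complete intersection in $I$ of $N-5$ members of $|t|$. By the Koszul complex, $H^i(\phi^{-1}(M),\cO(jt))=0$ for $i=1,2$. Since $\phi^{-1}(M)$ is a $\PP^1$-bundle over $M$, we are done.
\end{proof}

\begin{theorem}\label{chern}
Let $X\subset\PP^N$ be a smooth connected nonlinear complex projective variety, with $b_2(X)=b_4(X)=1$. If $c_2(X)$ and $c_3(X)$ are integer multiples of $h^2$ and $h^3$ in rational cohomology, then $X^\vee$ is a hypersurface.
\end{theorem}

\begin{proof}
Otherwise Lemma \ref{reduction} puts us in the situation studied above. The normal bundle of $M\subset\PP^5$ has determinant $\cO_M(a+2)$, by Lemmas \ref{divisors} and \ref{tangent}. The Serre construction \cite[Chapter I, Theorem 5.1.1]{oss} therefore provides a rank two vector bundle $G$ on $\PP^5$ and an exact sequence
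$$0\ra\cO_{\PP^5}\ra G\ra\cI_M(a+2)\ra 0,$$
with $G|_M\simeq\cE(t)|_M$. By Proposition \ref{threefold}, $H^2(G(j))=H^3(G(j))=0$ for all $j$.

A theorem of Mohan Kumar, Peterson and Rao \cite{kpr} states that a rank two bundle on $\PP^r$, $r\ge 4$, splits if all its twists have vanishing $H^i$ for $1<i<r-1$. So $G$ splits, and $\cE|_M\simeq\cO_M(m_1)\oplus\cO_M(m_2)$ for some integers $m_1,m_2$. Then $a=m_1+m_2$ and $e=m_1m_2$, hence $4e\le a^2$. This contradicts Proposition \ref{nojump}.
\end{proof}

\subsection{Small codimension}

\begin{theorem}\label{main}
Let $X\subset\PP^N$ be a smooth connected nonlinear complex projective variety whose dual is not a hypersurface. Then
$$\delta\le 6\qquad\mathrm{and}\qquad \dim X\le\codim X+5.$$
Both bounds are attained.
\end{theorem}

\begin{proof}
A general linear projection embeds $X$ in a projective space of dimension $r=\dim\Sec(X)=2n+1-\delta$. By the Barth--Larsen theorem \cite{lar}, the restriction $H^i(\PP^r,\ZZ)\ra H^i(X,\ZZ)$ is an isomorphism for $i\le 2n-r=\delta-1$.

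If $\delta\ge 7$, we get $H^{2j}(X,\ZZ)=\ZZ h^j$ for $j\le 3$. Then \eqref{H} holds, contrary to Theorem \ref{chern}. So $\delta\le 6$, and $n-c\le\delta-1\le 5$.

The spinor tenfold in $\PP^{15}$ is projectively equivalent to its dual \cite{ein}, so its dual defect is four. It has $n-c=5$, and hence $\delta=6$.
\end{proof}

\paragraph{Remark.} The spinor tenfold satisfies all the conditions in \eqref{H} except the one on $c_3$, which therefore cannot be dropped from Theorem \ref{chern}.

\paragraph{Remark.} For $c\ge 5$, Theorem \ref{main} contains Landman's inequality $n\le 2c$, and it is strictly stronger for $c\ge 6$. For $c=3$ that inequality follows from Theorem \ref{chern}: if $n\ge 7$, then \eqref{H} holds by the Barth--Larsen theorem and the self-intersection formula $c_3(\cN_{X/\PP^N})=(\deg X)h^3$. Since codimension two is classical, the only case of Landman's conjecture not covered by these statements is that of ninefolds in $\PP^{13}$.

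\end{document}
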